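\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\bi}{\mathbf i}
\newcommand{\bk}{\mathbf k}
\newcommand{\C}{\mathcal C}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title{The wave kinetic equation beyond blow-up for the nonlinear Schr\"odinger equation with weak white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the wave kinetic equation past its blow-up time from the cubic Schr\"odinger equation on a large torus, when the frequency of each Fourier mode is perturbed by an independent white noise of vanishing intensity. For isotropic spectra in three dimensions, and noise that vanishes slowly enough, the spectrum converges along subsequences to a global weak solution of the kinetic equation. If the initial spectrum is positive at the origin, any fraction of the mass below one condenses there in finite kinetic time. For noise of small polynomial size, we obtain convergence on the whole lifespan of the classical solution in every dimension $d\ge2$, without symmetry. The proof treats the dynamics as a resonance-based scheme for the kinetic equation: conditional expectations of the oscillatory integrals give the collision operator, and the fluctuations cancel in mean square.
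\end{abstract}

{\footnotesize\noindent\textbf{2020 Mathematics Subject Classification.} 35Q55, 60H15, 82C40.\\
\textbf{Key words and phrases.} Wave turbulence, wave kinetic equation, condensation, white noise dispersion, resonance-based expansion.}

\section{Introduction}

The nonlinear Schr\"odinger equation (NLSE) with a weak white noise in its dispersion relation,
\begin{align}\label{nls}
du=\bi\Delta u\,dt+\bi\lambda|u|^2u\,dt+\bi\sqrt\nu\sum_{k\in\mathbb Z_L^d}u_ke^{\bi k\cdot x}\circ dB_k(t),
\end{align}
with $\lambda\in\R\setminus\{0\}$ and $\nu>0$, describes interacting waves whose frequencies fluctuate in time. Here $x\in\mathbb T_L^d=(\R/2\pi L\mathbb Z)^d$, $\mathbb Z_L^d=L^{-1}\mathbb Z^d$, $u=\sum_ku_ke^{\bi k\cdot x}$, the $B_k$ are independent real Brownian motions, and the integral is of Stratonovich type. The noise leaves every $|u_k|$ unchanged, so only the nonlinearity moves mass between modes. We take
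\[
u_k(0)=L^{-d/2}\sqrt{f_0(k)}\,e^{\bi\theta_k},
\]
where $f_0\ge0$ is a Schwartz function of mass $M=\int f_0$, and the phases $\theta_k$ are uniform, mutually independent and independent of the noise. Wave turbulence theory (see \cite{Naz}) predicts that, for large $L$ and small $\lambda,\nu$, the spectrum on the kinetic time scale,
\begin{align}\label{spectrum}
\mu_t=\sum_{k}|u_k(t/\lambda^2)|^2\,\delta(\cdot-k),
\end{align}
follows the wave kinetic equation
\begin{align}\label{wke}
\partial_tf(k)=4\pi\iint\delta\big(2(k_1-k)\cdot(k_3-k)\big)\big(f_1f_2f_3+f_1f_3f-f_1f_2f-f_2f_3f\big)\,dk_1dk_3,
\end{align}
where $f=f(k)$, $f_j=f(k_j)$ and $k_2=k_1+k_3-k$.

Much work has gone into justifying this prediction. Without noise, \cite{LS} treated equilibrium correlations on a lattice, and \cite{BGHS,CG} reached times below the kinetic scale. Deng and Hani derived \eqref{wke} for $d\ge3$, first for short kinetic times \cite{DH1} and then for as long as its solution stays smooth \cite{DH2}. Models with damping and additive forcing were studied in \cite{DK,GH}. Noise acting only on the phases was used in \cite{Faou} to obtain linearized three-wave kinetic equations. With such noise, three-wave kinetic equations were derived from a discrete KdV-type equation for short kinetic times in \cite{ST,HRST}.

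All of these derivations concern regular kinetic solutions. Escobedo and Vel\'azquez \cite{EV} proved that isotropic solutions of \eqref{wke} in $d=3$ can blow up in finite time. They also constructed global measure-valued solutions, which can develop an atom at $k=0$. This is the kinetic picture of wave condensation, familiar in physics \cite{SeT,LLPR}. It raises the question whether these weak solutions still describe a nonlinear Schr\"odinger dynamics after the blow-up time. We know of no earlier result on this question, with or without noise. One obstacle is that perturbative expansions rely on bounds for the spectrum which fail at blow-up. Another is that the waves must be controlled for a time of order $\lambda^{-2}$, much longer than the time $|\lambda|^{-1}$ reached by direct iteration.

We answer the question for \eqref{nls} with slowly vanishing noise. The method comes from the error analysis of Cui and Maierhofer \cite{CM} for the NLSE with white noise dispersion \cite{dBD}. They freeze the twisted variable over one time step, so that the noise enters only through oscillatory integrals. They then take conditional expectations of these integrals, which shows that the local errors largely cancel. Our contributions are as follows.

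\begin{itemize}
\item The dynamics as a resonance-based scheme. We expand to second order and condition on the state one step earlier than in \cite{CM}. The mean increment of the spectrum is then an Euler step for \eqref{wke}, with $\delta$ broadened to width $\nu$. The same delay restores an $L^\infty$ bound at each step, so we need neither small data nor a frequency truncation (Theorem \ref{thm-global}).

\item Classical solutions. Let $d\ge2$, $\lambda,\nu\to0$ and $|\lambda|^{-1/A}\le L\le|\lambda|^{-A}$, with $A\ge1$ arbitrary. If $\nu\ge|\lambda|^\kappa$ for a small $\kappa(d,A)>0$, then $\mu_t$ converges to the classical solution throughout its lifespan (Theorem \ref{thm-classical}).

\item Derivation beyond blow-up. If moreover $d=3$, $f_0$ is radial and $\nu\log(1/|\lambda|)\to\infty$, then along subsequences
\begin{align}\label{main}
\sup_{0\le t\le T}\|\mu_t-\bar\mu_t\|_{BL}\to0\quad\text{in probability, for every }T<\infty,
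\end{align}
where $\bar\mu$ is a global weak solution of \eqref{wke} (Theorem \ref{thm-weak}). Here $\|\cdot\|_{BL}$ is the bounded Lipschitz norm.

\item Condensation for the NLSE. If in addition $f_0(0)>0$, then for each $\beta>0$ there is $T_\beta<\infty$ such that
\[
\PP\big(\mu_t(\{|k|<r\})\ge M-\beta\big)\to1\qquad\text{for all }t\ge T_\beta,\ r>0,
\]
along the full sequence (Corollary \ref{cor}).
\end{itemize}

The noise disappears from the limit equation, but it is stronger than the nonlinearity and is essential to the proof. We make no claim about $\nu=0$. Averaging over fast random phases is a classical idea; see \cite{Kha}, and \cite{LO} for weakly coupled oscillators. The Wong--Zakai interpolation of \cite{CM} is not needed here, since the oscillatory integrals never have to be evaluated pathwise.

Section \ref{sec2} constructs the expansion, and section \ref{sec3} contains the error analysis. Section \ref{sec4} removes the broadening and proves condensation. Section \ref{sec5} lists open questions, and three lemmas are proved in Appendix \ref{app}.

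\section{Resonance-based expansion}\label{sec2}

In this section we expand the spectrum over two consecutive time steps. Fix $d\ge2$, $A\ge1$, $T>0$ and $f_0$. We set
\[
\varepsilon=|\lambda|,\qquad\Lambda=\varepsilon^{-\kappa},\qquad h=\Lambda^2,\qquad\tau=\lambda^2h,
\]
so that $h$ is the step size for \eqref{nls} and $\tau$ is the kinetic step size. We assume that $\varepsilon$ is small and that
\begin{align}\label{regime}
\varepsilon^{-1/A}\le L\le\varepsilon^{-A},\qquad\Lambda^{-1}\le\nu\le1.
\end{align}

Constants in $a\lesssim b$ may depend on $d,A,\kappa,T,f_0$ and on moment exponents, but not on $\lambda,\nu,L$. We write $a\preceq b$ if $a\lesssim\Lambda^mb$ with $m$ \emph{depending only on $d$}. Finitely many such exponents occur, and we choose $\kappa=\kappa(d,A)$ so that $\Lambda^m\le\varepsilon^{-1/(16dA)}$ for all of them. We then fix an integer $s=s(d,A)\ge d$ with
\begin{align}\label{choice-s}
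L^{d/2}\Lambda^{d/2-s}\le\varepsilon^2.
\end{align}
The symbol $O(\varepsilon^\infty)$ means $O(\varepsilon^b)$ for every $b$. Since $\nu h\ge\Lambda$, we have $e^{-\nu h/2}=O(\varepsilon^\infty)$.

The torus carries its normalized measure, and $\|g\|_{H^s}^2=\sum_k\la k\ra^{2s}|g_k|^2$ with $\la k\ra=(1+|k|^2)^{1/2}$. Summable sequences on $\mathbb Z_L^d$ are identified with atomic measures on $\R^d$. For a measure $a$ we write $\la\varphi,a\ra=\int\varphi\,da$. We denote its total variation by $\|a\|_{TV}$, and $\|a\|_{BL}$ is the supremum of $\la\varphi,a\ra$ over $|\varphi|\le1$, $\operatorname{Lip}\varphi\le1$.

\subsection{The random propagator}

The linear flow of \eqref{nls} is
\[
(S(t,r)g)_k=e^{-\bi|k|^2(t-r)+\bi\sqrt\nu(B_k(t)-B_k(r))}g_k.
\]
It is unitary and strongly continuous on $H^s$. With $N(g)=|g|^2g$, a solution of \eqref{nls} is a continuous $H^s$-valued process satisfying
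\[
u(t)=S(t,0)u(0)+\bi\lambda\int_0^tS(t,r)N(u(r))\,dr.
\]
The twisted variable $S(t,0)^{-1}u(t)$ solves a locally Lipschitz differential equation in $H^s$. Hence there is a unique maximal solution. It is adapted to the filtration $\mathcal F_t$ generated by $u(0)$ and the noise, and it continues as long as its $H^s$ norm stays bounded. The spectrum $n_k(t)=|u_k(t)|^2$ satisfies
\begin{align}\label{ndot}
\dot n=\lambda q(u),\qquad q_k(g)=-2\operatorname{Im}\big(\overline{g_k}\,N(g)_k\big).
\end{align}
In particular the mass $\sum_kn_k$ is conserved.

We call $z\in H^s$ \emph{admissible} if
\[
\|z\|_{L^2}^2\le M+1,\qquad\|z\|_{L^\infty}\le\Lambda^3,\qquad X:=1+\|z\|_{H^s}^2\le\varepsilon^{-1}.
\]
To such a state we attach a norm on functions and a norm on sequences,
\[
\tn g=\|g\|_{L^\infty}+X^{-1/2}\|g\|_{H^s},\qquad|a|_z=\sum_k\omega_k|a_k|,\quad\omega_k=1+X^{-1}\la k\ra^{2s}.
\]
The standard product estimate $\|fg\|_{H^s}\lesssim\|f\|_{L^\infty}\|g\|_{H^s}+\|g\|_{L^\infty}\|f\|_{H^s}$ is uniform in $L$, because its homogeneous version is scale invariant. Also $\sum_k\omega_k|g_k|^2\le\tn g^2$. Therefore
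\begin{align}\label{algebra}
\tn{fg}\lesssim\tn f\,\tn g,\qquad\sum_k\omega_k|f_k||g_k|\le\tn f\,\tn g.
\end{align}
The following lemma is proved in Appendix \ref{app1}.

\begin{lemma}\label{lem-prop}
Let $z$ be admissible, $g\in H^s$ deterministic, $r\ge0$ and $1\le p<\infty$. Then
\[
\Big\|\sup_{r\le t\le r+2h}\tn{S(t,r)g}\Big\|_{L^p(\PP)}\lesssim\Lambda^{4d+1}\tn g,\qquad
\big\|\,\|S(h,0)z\|_{L^\infty}\big\|_{L^p(\PP)}\lesssim\Lambda.
\]
The random initial datum also satisfies $\big\|\,\|u(0)\|_{L^\infty}\big\|_{L^p(\PP)}\lesssim\Lambda$.
\end{lemma}

The second estimate improves on the bound assumed for $z$. This prevents the amplitude from building up over many steps.

\subsection{Expansion over two steps}

Let $u$ now start from a deterministic admissible state $z$. Freezing the twisted variable gives the iterates
\[
v(t)=S(t,0)z,\qquad w(t)=\bi\int_0^tS(t,r)N(v(r))\,dr.
\]
With $q'$ the real derivative of $q$, define
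\[
P_1=\int_h^{2h}q(v(t))\,dt,\qquad P_2=\int_h^{2h}q'(v(t))w(t)\,dt.
\]

\begin{proposition}\label{prop-exp}
The $L^p(\PP)$ norms of $|P_1|_z$ and $|P_2|_z$ are $\preceq1$ for every $p<\infty$. There is an event $\mathcal E(z)\in\mathcal F_{2h}$, of probability $1-O(\varepsilon^\infty)$ uniformly in $z$, on which $u$ exists on $[0,2h]$ and
\begin{gather}
\|u(h)\|_{L^\infty}\le\Lambda^3,\qquad\sup_{t\le2h}|n(t)-n(0)|_z\preceq\varepsilon,\label{small-step}\\
|n(2h)-n(h)-\lambda P_1-\lambda^2P_2|_z\preceq\varepsilon^3.\label{expansion}
\end{gather}
\end{proposition}

\begin{proof}
Let $\zeta$ be the first time at which $\tn{u}\ge\Lambda^{4d+5}$. The solution cannot blow up before this level is reached. Define
\begin{align*}
y_1(t)&=\bi\int_0^tS(t,r)\mathbf 1_{r<\zeta}N(u(r))\,dr,\\
y_2(t)&=\frac\bi\lambda\int_0^tS(t,r)\mathbf 1_{r<\zeta}\big(N(u(r))-N(v(r))\big)\,dr.
\end{align*}
Then
\begin{align}\label{u-exp}
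u=v+\lambda y_1=v+\lambda w+\lambda^2y_2\qquad\text{on }[0,\zeta\wedge2h].
\end{align}
For any adapted process $g$, the propagators $S(t,r)$, $t\ge r$, are independent of $g(r)$. Lemma \ref{lem-prop}, applied conditionally on $\mathcal F_r$, and Minkowski's inequality give
\[
\Big\|\sup_{t\le2h}\tn{\textstyle\int_0^tS(t,r)g(r)dr}\Big\|_{L^p(\PP)}\preceq\sup_{r\le2h}\big\|\,\tn{g(r)}\,\big\|_{L^p(\PP)}.
\]
By Lemma \ref{lem-prop}, each $L^p(\PP)$ norm of $\sup_t\tn v$ is $\lesssim\Lambda^{4d+4}$. Using \eqref{algebra} and \eqref{u-exp}, we find in turn that those of $\sup_t\tn w$, $\sup_t\tn{y_1}$ and $\sup_t\tn{y_2}$ are $\preceq1$.

For a large $m=m(d)$, let $\mathcal E(z)$ be the event
\[
\sup_{t\le2h}\tn v\le\tfrac14\Lambda^{4d+5},\qquad\sup_{t\le2h}\big(\tn w+\tn{y_1}+\tn{y_2}\big)\le\Lambda^m,\qquad\|v(h)\|_{L^\infty}\le\Lambda^2.
\]
By Markov's inequality, its complement has probability $\lesssim\Lambda^{-p}$ for all $p$. On $\mathcal E(z)$, identity \eqref{u-exp} gives $\tn u\le\frac12\Lambda^{4d+5}$ up to $\zeta\wedge2h$. Hence $\zeta>2h$, and also $\|u(h)\|_{L^\infty}\le\Lambda^3$.

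By \eqref{algebra}, $q$ comes from a real quadrilinear map that is bounded from $\tn\cdot$ to $|\cdot|_z$. This bounds $P_1$ and $P_2$. Inserting \eqref{u-exp} into \eqref{ndot} proves the remaining claims.
\end{proof}

\section{Mean-square error analysis}\label{sec3}

We now compare the spectrum with the solution of a broadened kinetic equation. For $k_1,k_2,k_3\in\R^d$ put $k_4=k_1-k_2+k_3$ and
\begin{gather*}
[\varphi]=\varphi(k_4)+\varphi(k_2)-\varphi(k_1)-\varphi(k_3),\\
\Omega=[\,|\cdot|^2\,]=2(k_1-k_2)\cdot(k_3-k_2),\qquad\delta_\nu(\Omega)=\frac1\pi\frac{2\nu}{4\nu^2+\Omega^2}.
\end{gather*}
For a finite measure $\mu$, define $\C_\nu(\mu)$ by
\begin{align}\label{collision}
\la\varphi,\C_\nu(\mu)\ra=4\pi\iiint\delta_\nu(\Omega)\,[\varphi]\,d\mu(k_1)d\mu(k_2)d\mu(k_3).
\end{align}
On densities this is the right-hand side of \eqref{wke} with $\delta_\nu$ in place of $\delta$. For $\mu\ge0$ we bound the collision frequency by
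\[
\Gamma(\mu)=\max_{j=1,2,3}\ \sup_{k_j}\iint G_j\prod_{i\in\{1,2,3\}\setminus\{j\}}d\mu(k_i),\qquad G_j=\frac1\nu\Big(1+\frac{\Omega^2}{\nu^2\la k_j\ra^2}\Big)^{-1}.
\]
Since $\delta_\nu(\Omega)\le G_j\le\nu^{-1}$, we have, for each $b\ge0$,
\begin{align}\label{moments}
\Gamma(\mu)\le\nu^{-1}\|\mu\|_{TV}^2,\qquad\int\la k\ra^b\,d|\C_\nu(\mu)|\lesssim\Gamma(\mu)\int\la k\ra^b\,d\mu.
\end{align}

Let $f^\nu$ solve $\partial_tf^\nu=\C_\nu(f^\nu)$ with initial value $f_0$. The operator $\C_\nu$ is cubic and bounded on $L^1(\la k\ra^bdk)$, so there is a unique local solution. It stays nonnegative, because the negative terms are $f^\nu$ times a bounded function. It conserves mass, and is therefore global with finite moments by \eqref{moments}.

\subsection{Stability}

Let $\|a\|_*$ be the supremum of $\la\varphi,a\ra$ over $|\varphi|\le1$, $\operatorname{Lip}\varphi\le\Lambda^3$. Thus $\|a\|_{BL}\le\|a\|_*\le\|a\|_{TV}$.

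\begin{proposition}\label{prop-stab}
Let $\mu,\mu'\ge0$ have masses $\lesssim1$ and first moments $\lesssim\Lambda$. If $\|\mu-\mu'\|_*\le\Lambda^{-1}$, then
\[
\Gamma(\mu+\mu')\lesssim1+\Gamma(\mu'),\qquad\|\C_\nu(\mu)-\C_\nu(\mu')\|_*\lesssim(1+\Gamma(\mu'))\|\mu-\mu'\|_*.
\]
\end{proposition}

\begin{proof}
We have $\nabla_{k_1}\Omega=2(k_3-k_2)$, $\nabla_{k_3}\Omega=2(k_1-k_2)$ and $|\nabla_{k_2}\Omega|^2=4|k_1-k_3|^2+8\Omega$. Thus, for $\{i,j,l\}=\{1,2,3\}$, we get $|\nabla_{k_i}\Omega|\lesssim|\Omega|^{1/2}+|k_j|+|k_l|$, and so
\begin{align}\label{grad}
|\nabla_{k_i}G_j|\lesssim\nu^{-2}\la k_l\ra,\qquad|\nabla_{k_i}\delta_\nu(\Omega)|\lesssim\nu^{-2}(\la k_j\ra+\la k_l\ra).
\end{align}
Integrating $G_j$ in $k_l$ against $\mu$ or $\mu'$ gives a function of $k_i$ that is $\lesssim\Lambda$ and has Lipschitz constant $\lesssim\Lambda^3$. Replacing $\mu+\mu'$ by $2\mu'$ in one factor at a time yields
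\[
\Gamma(\mu+\mu')\le4\Gamma(\mu')+C\Lambda\|\mu-\mu'\|_*,
\]
which is the first claim.

For the second, let $|\varphi|\le1$ and $\operatorname{Lip}\varphi\le\Lambda^3$. Telescoping in \eqref{collision} gives
\[
\la\varphi,\C_\nu(\mu)-\C_\nu(\mu')\ra=\sum_{i=1}^3\la\psi_i,\mu-\mu'\ra.
\]
Here $\psi_i(k_i)$ is the integral of $4\pi\delta_\nu(\Omega)[\varphi]$ in the other two variables, each against $\mu$ or $\mu'$. Hence $|\psi_i|\lesssim\Gamma(\mu+\mu')$. By \eqref{grad}, $\operatorname{Lip}\psi_i\lesssim\Lambda^3\Gamma(\mu+\mu')+\Lambda^3$, and the claim follows.
\end{proof}

\subsection{Local error}

In the setting of Proposition \ref{prop-exp}, put
\[
n=n(0),\qquad J=\sum_kn_k^2,\qquad D=\mathbf 1_{\mathcal E(z)}\big(n(2h)-n(h)\big).
\]
The quantity $J$ is small when the mass is spread over many modes. We write $\sum_\bk$ for sums over lattice quartets $\bk=(k_1,\dots,k_4)$ with $k_4=k_1-k_2+k_3$, and abbreviate $n_i=n_{k_i}$. The inequality $2n_1n_4\le n_1^2+n_4^2$ and the symmetry $\bk\mapsto(k_4,k_3,k_2,k_1)$ give
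\begin{align}\label{quartic}
\sum_\bk\delta_\nu(\Omega)n_1n_2n_3n_4\le\Gamma(n)J,\qquad\text{and hence}\qquad\la n,\C_\nu(n)\ra\le8\pi\Gamma(n)J.
\end{align}

\begin{proposition}\label{prop-local}
We have $\E D=\tau\C_\nu(n)+\tau\rho+\rho'$, where
\begin{align}\label{mean}
\|\rho\|_{TV}\lesssim\Lambda J,\qquad|\rho|_z\lesssim\Lambda J^{1/2},\qquad|\rho'|_z\preceq\varepsilon^3.
\end{align}
Moreover, for some $m=m(d)$ and every partition $\mathcal Q$ of $\mathbb Z_L^d$,
\begin{align}\label{variance}
\E\sum_{Q\in\mathcal Q}D(Q)^2\lesssim\tau\Gamma(n)J+\Lambda^m\varepsilon^4.
\end{align}
\end{proposition}

\begin{proof}
By Proposition \ref{prop-exp}, $|\E D-\lambda\E P_1-\lambda^2\E P_2|_z\preceq\varepsilon^3$, and $\|D-\lambda P_1\|_{TV}$ has $L^2(\PP)$ norm $\preceq\varepsilon^2$. It therefore suffices to study $P_1$ and $P_2$.

\textbf{Step 1: The oscillatory factors.} Let $\varphi$ be real with $|\varphi(k)|\le\omega_k$. Symmetrization gives
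\[
\la\varphi,q(g)\ra=\frac\bi2\sum_\bk[\varphi]\,\Pi_\bk(g),\qquad\Pi_\bk(g)=g_{k_1}\overline{g_{k_2}}g_{k_3}\overline{g_{k_4}}.
\]
We keep only quartets with $\{k_1,k_3\}\cap\{k_2,k_4\}=\emptyset$, since otherwise $[\varphi]=0$. Such a quartet is called degenerate if $k_1=k_3$ or $k_2=k_4$, and generic otherwise.

The two largest $|k_i|$ are comparable, so $|[\varphi]|\lesssim\sum_{i<j}(\omega_{k_i}\omega_{k_j})^{1/2}$. Also $\sum_k|z_k|\lesssim L^{d/2}X^{1/2}$. By Young's inequality, all series below converge absolutely, with sums of absolute values at most $\varepsilon^{-C}$. Terms that carry a factor $e^{-\nu h/2}$ therefore contribute $O(\varepsilon^\infty)$ in total, uniformly in $\varphi$.

Under $S(t,r)$, a monomial $\prod_kg_k^{a_k}\overline{g_k}^{\,b_k}$ is multiplied by a phase independent of $\mathcal F_r$. With $\alpha=a-b$, the expectation of this phase has modulus $e^{-\nu|\alpha|^2(t-r)/2}$. If $\alpha=0$, the monomial is invariant and we call it paired. For $\Pi_\bk$, denote the phase by $e_\bk(t,r)$. Then
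\begin{align}\label{phase}
\E[e_\bk(t,r)\,|\,\mathcal F_r]=e^{(\bi\Omega-\gamma_\bk)(t-r)},
\end{align}
where $\gamma_\bk=2\nu$ for generic quartets and $\gamma_\bk=3\nu$ for degenerate ones. Since $P_1$ involves only times $t\ge h$, we get $|\E P_1|_z=O(\varepsilon^\infty)$.

\textbf{Step 2: The collision operator.} Let $\dot\Pi_\bk(g)=\Pi_\bk'(g)(\bi N(g))$, a sum of monomials of degree six. By the definition of $w$,
\[
\la\varphi,P_2\ra=\frac\bi2\sum_\bk[\varphi]\int_h^{2h}\int_0^te_\bk(t,r)\,\dot\Pi_\bk(v(r))\,dr\,dt.
\]
Take expectations, conditioning first on $\mathcal F_r$. An unpaired monomial in $\dot\Pi_\bk$ acquires a factor of modulus at most $e^{-\gamma_\bk(t-r)-\nu r/2}\le e^{-\nu h/2}$. For a paired monomial, the integral in $r$ equals $(\gamma_\bk-\bi\Omega)^{-1}+O(\varepsilon^\infty)$.

To find the paired monomials, replace $g_{k_1}$ in $\Pi_\bk$ by $g_a\overline{g_b}g_c$, where $a-b+c=k_1$. Pairing means $\{a,c,k_3\}=\{b,k_2,k_4\}$ as multisets. As $k_3\notin\{k_2,k_4\}$, this holds exactly when $b=k_3$ and $\{a,c\}=\{k_2,k_4\}$. The other three factors are treated in the same way. For generic $\bk$, the paired part of $\dot\Pi_\bk(v(r))$ is thus
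\[
2\bi\,(n_2n_3n_4-n_1n_3n_4+n_1n_2n_4-n_1n_2n_3).
\]
For degenerate $\bk$ the same products occur, some with coefficient one instead of two.

Exchanging $k_2$ and $k_4$ preserves $[\varphi]$ and $\Omega$. The map $\bk\mapsto(k_2,k_1,k_4,k_3)$ changes the sign of both. The generic quartets therefore contribute
\[
2h\sum_{\bk\text{ generic}}[\varphi]\,n_1n_2n_3\Big(\frac1{2\nu-\bi\Omega}+\frac1{2\nu+\bi\Omega}\Big)=4\pi h\sum_{\bk\text{ generic}}\delta_\nu(\Omega)[\varphi]\,n_1n_2n_3
\]
to $\E\la\varphi,P_2\ra$, up to $O(\varepsilon^\infty)$. Hence $\E P_2=h\C_\nu(n)+h\rho+O(\varepsilon^\infty)$ in the norm $|\cdot|_z$, where $\rho$ collects the degenerate quartets. Up to symmetry these have the form $(j,l,j,2j-l)$, so
\[
|\la\varphi,\rho\ra|\lesssim\nu^{-1}\sum_{j,l}|[\varphi]|\,n_jn_l\,(n_j+n_{2j-l}).
\]
If $|\varphi|\le1$, this is $\lesssim\Lambda J$ by the Cauchy--Schwarz inequality. If $|\varphi|\le\omega$, we use $|[\varphi]|\lesssim\omega_j+\omega_l$, $\sup_kn_k\le J^{1/2}$ and $|n|_z\lesssim1$ to obtain $\Lambda J^{1/2}$. This proves \eqref{mean}.

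\textbf{Step 3: The fluctuation.} Let $I_\bk=\int_h^{2h}\Pi_\bk(v(t))\,dt$. If $\Pi_\bk$ and $\Pi_{\bk'}$ are different monomials, then $\Pi_\bk\overline{\Pi_{\bk'}}$ is unpaired. Its phase over $[0,h]$ is independent of the later increments, so
\[
|\E I_\bk\overline{I_{\bk'}}|\le h^2e^{-\nu h/2}|\Pi_\bk(z)||\Pi_{\bk'}(z)|.
\]
Each monomial arises from at most four quartets. With $\xi=\gamma_\bk-\bi\Omega$, formula \eqref{phase} and $\nu h\ge1$ give
\[
\E|I_\bk|^2=2n_1n_2n_3n_4\operatorname{Re}\Big(\frac h\xi-\frac{1-e^{-\xi h}}{\xi^2}\Big)\lesssim h\,\delta_\nu(\Omega)\,n_1n_2n_3n_4.
\]
Since $\sum_Q|[\mathbf 1_Q]|\le4$, we conclude from \eqref{quartic} that $\E\sum_QP_1(Q)^2\lesssim h\Gamma(n)J+O(\varepsilon^\infty)$. This proves \eqref{variance}.
\end{proof}

\subsection{Global error}

A single step may change the spectrum by an amount of order $\varepsilon$, up to powers of $\Lambda$, and about $\varepsilon^{-2}$ steps are needed. We sum the increments by means of their conditional expectations.

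\begin{theorem}\label{thm-global}
Let $d\ge2$, $A\ge1$ and $\kappa=\kappa(d,A)$ as above. For every $T>0$ and $f_0$ there are $c,\varepsilon_0>0$ with the following property. Suppose that $\varepsilon\le\varepsilon_0$, that \eqref{regime} holds, and that
\[
K:=1+\sup_{t\le T}\Gamma(f^\nu_t)\le c\log(1/\varepsilon).
\]
Then, with probability at least $1-\varepsilon^\kappa$, the solution of \eqref{nls} exists on $[0,T\lambda^{-2}]$ and
\[
\sup_{t\le T}\|\mu_t-f^\nu_t\|_{BL}\le\varepsilon^\kappa.
\]
\end{theorem}

\begin{proof}
Choose $c$ so that each Gronwall factor $e^{CKT}$ below is at most $\Lambda$. By \eqref{moments}, the first moment of $f^\nu_t$ is then $\lesssim\Lambda$. Put $\vartheta=\varepsilon^{1/A}$ and $j_*=\lfloor T/\tau\rfloor$, and write
\[
n^j=n(jh),\qquad X_j=1+\|u(jh)\|_{H^s}^2,\qquad J_j=\sum_k(n_k^j)^2,\qquad e_j=\|n^j-f^\nu_{j\tau}\|_*.
\]

\textbf{Step 1: Stopping.} Let $\mathcal G_j\in\mathcal F_{jh}$ be the event that $u$ exists on $[0,jh]$ and that, for all $i\le j$,
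\begin{align}\label{good}
u(ih)\text{ is admissible},\qquad J_i\le\vartheta,\qquad e_i\le\Lambda^{-1}.
\end{align}
Initially $X_0\lesssim1$, $J_0\lesssim L^{-d}\le\vartheta^2$ and $e_0\lesssim\Lambda^3/L\preceq\vartheta$. Together with Lemma \ref{lem-prop}, this gives $\PP(\mathcal G_0)=1-O(\varepsilon^\infty)$. On $\mathcal G_j$ we have $\Gamma(n^j)\lesssim K$ by Proposition \ref{prop-stab}, and $\Lambda J_j^{1/2}\le1$.

For $1\le j\le j_*$, we apply Propositions \ref{prop-exp} and \ref{prop-local} on $\mathcal G_{j-1}$, conditionally on $\mathcal F_{(j-1)h}$, with $z=u((j-1)h)$. Let $\mathcal E_j$ be the corresponding event, and define
\[
D_j=\mathbf 1_{\mathcal G_{j-1}\cap\mathcal E_j}(n^{j+1}-n^j),\qquad\mathcal E=\mathcal G_0\cap\bigcap_{j=1}^{j_*}(\mathcal E_j\cup\mathcal G_{j-1}^c).
\]
Then $\PP(\mathcal E^c)=O(\varepsilon^\infty)$. Let $\sigma$ be the first $j\le j_*$ for which $\mathcal G_j$ fails, and $\sigma=j_*$ if there is none. On $\mathcal E$ we have $\sigma\ge1$, the solution exists up to $(\sigma+1)h$, and
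\begin{align}\label{telescope}
n^{(l\wedge\sigma)+1}=n^1+\sum_{j=1}^lD_j,\qquad0\le l\le j_*.
\end{align}
By \eqref{small-step}, on $\mathcal E$ and for $1\le j\le\sigma$, the numbers $X_{j-1},X_j,X_{j+1}$ are within a factor two of each other. Likewise, $n^{j-1},n^j,n^{j+1}$ differ by $\preceq\varepsilon$ in total variation. Moreover $\|u(\sigma h)\|_{L^\infty}\le\Lambda^3$. We will show that, with high probability, the other conditions in \eqref{good} also hold at $i=\sigma$.

\textbf{Step 2: Bounds for $X$ and $J$.} The increments considered here are bounded by powers of $\varepsilon^{-1}$. Inserting or removing $\mathbf 1_{\mathcal E}$ in their expectations therefore costs $O(\varepsilon^\infty)$.

By \eqref{moments} and \eqref{mean},
\[
\E\Big[\sum_k\la k\ra^{2s}(D_j)_k\,\Big|\,\mathcal F_{(j-1)h}\Big]\le C\tau K\,\mathbf 1_{\mathcal G_{j-1}}X_{j-1}.
\]
Thus, by \eqref{telescope}, the numbers $x_l=\E[\mathbf 1_{\mathcal E}X_{(l\wedge\sigma)+1}]$ satisfy $x_l\le C+C\tau K\sum_{j<l}x_j$. Gronwall's inequality gives $x_{j_*}\preceq1$.

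Next, on $\mathcal E$ and for $2\le j\le\sigma$,
\[
J_{j+1}-J_j\le2\la n^{j-1},D_j\ra+\|D_{j-1}\|_{\ell^2}^2+2\|D_j\|_{\ell^2}^2.
\]
For $j=1$ the middle term is replaced by $\|n^1-n^0\|_{\ell^2}^2\preceq\varepsilon^2$. We use \eqref{quartic}, \eqref{mean}, and \eqref{variance} for the partition into points. On $\mathcal G_{j-1}$ they give
\begin{align*}
\E\big[2\la n^{j-1},D_j\ra+3\|D_j\|_{\ell^2}^2\,\big|\,\mathcal F_{(j-1)h}\big]
&\lesssim\tau KJ_{j-1}+\tau\Lambda J_{j-1}^{3/2}+\Lambda^m\big(\varepsilon^3J_{j-1}^{1/2}+\varepsilon^4\big)\\
&\lesssim\tau KJ_{j-1}+\Lambda^{2m}\varepsilon^4.
\end{align*}
Since $j_*\lesssim\varepsilon^{-2}$ and $\varepsilon\le\vartheta$, the same Gronwall argument yields $\E[\mathbf 1_{\mathcal E}J_{\sigma+1}]\preceq\vartheta^2$. Passing from $\sigma+1$ to $\sigma$ and applying Markov's inequality, we get
\begin{align}\label{XJ}
\PP\big(\mathcal E\cap\{X_\sigma>\varepsilon^{-1}\text{ or }J_\sigma>\vartheta\}\big)\preceq\vartheta.
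\end{align}

\textbf{Step 3: The accumulated fluctuation.} Put
\[
\mathcal M_l=\sum_{j=1}^l\big(D_j-\E[D_j\,|\,\mathcal F_{(j-1)h}]\big).
\]
By \eqref{mean}, \eqref{telescope} and \eqref{small-step}, on $\mathcal E$ and for $l\le\sigma$,
\begin{align}\label{euler}
n^l=n^0+\tau\sum_{j<l}\C_\nu(n^j)+\mathcal M_l+\mathcal R_l,\qquad\|\mathcal R_l\|_{TV}\preceq\vartheta.
\end{align}
Solving for $\mathcal M_l$ and using \eqref{moments}, \eqref{choice-s} and $X_j\le2\varepsilon^{-1}$, we find
\begin{align}\label{Mtail}
\|\mathcal M_l\|_{TV}\preceq1,\qquad|\mathcal M_l|(\{|k|>\Lambda\})\preceq\vartheta.
\end{align}

Partition $\R^d$ into cubes $Q$ of side $\vartheta^{1/(2d)}$. Since $D_j$ is $\mathcal F_{(j+1)h}$-measurable, the even and the odd terms of $\mathcal M_l$ form two martingales. Doob's inequality and \eqref{variance} give
\[
\E\max_{l\le j_*}\sum_Q\mathcal M_l(Q)^2\lesssim j_*\big(\tau K\vartheta+\Lambda^m\varepsilon^4\big)\preceq\vartheta.
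\]
Outside an event of probability $\preceq\vartheta^{1/4}$, this maximum is at most $\vartheta^{3/4}$. The number of cubes meeting $\{|k|\le\Lambda\}$ is $\preceq\vartheta^{-1/2}$. Replace a test function by a constant on each of them, and use the Cauchy--Schwarz inequality and \eqref{Mtail}. On the rest of $\mathcal E$ this gives
\[
\max_{l\le\sigma}\|\mathcal M_l\|_*\preceq\vartheta^{-1/4}\vartheta^{3/8}+\vartheta^{1/(2d)}+\vartheta\preceq\vartheta^{1/(4d)}.
\]

\textbf{Step 4: Conclusion.} The sequence $f^\nu_{l\tau}$ satisfies \eqref{euler} with initial value $f_0$, no martingale, and a remainder $\lesssim\tau\nu^{-2}\preceq\vartheta$. Proposition \ref{prop-stab} applies for $j<\sigma$, so
\[
e_l\le C\Lambda^m\vartheta^{1/(4d)}+C\tau K\sum_{j<l}e_j,\qquad l\le\sigma.
\]
Hence $e_l\preceq\vartheta^{1/(4d)}$, which is $o(\Lambda^{-1})$ by the choice of $\kappa$. With \eqref{XJ}, this shows that $\mathcal G_\sigma$ holds outside an event of probability $\preceq\vartheta^{1/4}$, again $o(\Lambda^{-1})$. Outside this event $\sigma=j_*$. The times between grid points, up to $(j_*+1)h$, are covered by \eqref{small-step} and $\|\partial_tf^\nu\|_{L^1}\lesssim\nu^{-1}$.
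\end{proof}

\begin{remark}
The randomness of the initial phases was used only to ensure $\|u(0)\|_{L^\infty}\le\Lambda^3$. The theorem holds for any deterministic phases with this property.
\end{remark}

\section{The vanishing noise limit}\label{sec4}

In this section we consider a sequence of parameters with
\begin{align}\label{limit}
\lambda\to0,\qquad\nu\to0,\qquad|\lambda|^{-1/A}\le L\le|\lambda|^{-A}.
\end{align}
Convergence of $\mu_t$ in probability on $[0,T]$ includes the assertion that $u$ exists on $[0,T\lambda^{-2}]$ with probability tending to one.

\subsection{Classical solutions}

Let $Y$ be the space of continuous $f$ with $\la k\ra^{d+1}f(k)\to0$ at infinity, normed by $\sup_k\la k\ra^{d+1}|f(k)|$. Denote the right-hand side of \eqref{wke} by $\C_0(f)$. The next lemma is proved in Appendix \ref{app2}.

\begin{lemma}\label{lem-Y}
Let $d\ge2$. The operators $\C_\nu$, $0\le\nu\le1$, come from uniformly bounded trilinear maps on $Y$. For each $f\in Y$, we have $\C_\nu(f)\to\C_0(f)$ in $Y$ as $\nu\to0$. Moreover, $\Gamma(f)\lesssim\|f\|_Y^2$ for $0\le f\in Y$.
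\end{lemma}

In particular, \eqref{wke} has a unique maximal solution $f\in C([0,T_*);Y)$ with initial value $f_0$. We call it the classical solution.

\begin{theorem}\label{thm-classical}
Let $d\ge2$, and assume \eqref{limit} and $\nu\ge|\lambda|^\kappa$. Then, for every $T<T_*$,
\[
\sup_{t\le T}\|\mu_t-f_t\|_{BL}\to0\quad\text{in probability.}
\]
\end{theorem}

\begin{proof}
By Lemma \ref{lem-Y}, the $\C_\nu$ are uniformly Lipschitz on bounded subsets of $Y$. They converge to $\C_0$ uniformly on the compact set $\{f_t:t\le T\}$. Gronwall's inequality, applied as long as $\|f^\nu_t-f_t\|_Y\le1$, shows that $f^\nu\to f$ in $C([0,T];Y)$. Thus $K$ stays bounded, and Theorem \ref{thm-global} applies.
\end{proof}

\subsection{Weak solutions beyond blow-up}

Let $d=3$. A rotation invariant measure is determined by its image $g$ on $[0,\infty)$ under $k\mapsto|k|^2$, and this correspondence preserves weak convergence in both directions. For $\psi\in C_b^2([0,\infty))$ and $x_1,x_2,x_3>0$, put $x_*=x_1-x_2+x_3$ and
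\[
W[\psi]=\pi\sqrt{\frac{\min(x_1,x_2,x_3,x_*)}{x_1x_2x_3}}\,\big(\psi(x_*)+\psi(x_2)-\psi(x_1)-\psi(x_3)\big),
\]
with $W[\psi]=0$ if $x_*\le0$. Let $W_\nu[\psi]$ be the average of $4\pi\delta_\nu(\Omega)[\psi(|\cdot|^2)]$ over the spheres $|k_i|^2=x_i$, $i=1,2,3$. The following lemma is proved in Appendix \ref{app3}.

\begin{lemma}\label{lem-W}
The function $W[\psi]$ extends continuously to $[0,\infty)^3$, and vanishes at the origin and at infinity. The functions $W_\nu[\psi]$ are bounded uniformly in $\nu\in(0,1]$. If $\psi'(0)=0$, then $W_\nu[\psi]\to W[\psi]$ uniformly as $\nu\to0$.
\end{lemma}

Following \cite{EV}, we call a weakly continuous family $(\bar\mu_t)_{t\ge0}$ of finite, nonnegative, rotation invariant measures a \emph{global weak solution} of \eqref{wke} if its images $g_t$ satisfy
\begin{align}\label{weak}
\la\psi,g_t\ra=\la\psi,g_0\ra+\int_0^t\int_{[0,\infty)^3}W[\psi]\,dg_r^{\otimes3}\,dr\qquad\text{for all }\psi\in C_b^2([0,\infty)).
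\end{align}
An atom at the origin takes part in the collisions.

\begin{theorem}\label{thm-weak}
Let $d=3$ and let $f_0$ be radial. Assume \eqref{limit} and $\nu\log(1/|\lambda|)\to\infty$. Then every subsequence has a further subsequence along which \eqref{main} holds. The limit $\bar\mu$ is a deterministic global weak solution with initial value $f_0$, and it conserves mass and energy.
\end{theorem}

\begin{proof}
By \eqref{moments}, $K\le1+M^2/\nu=o(\log(1/\varepsilon))$. Hence Theorem \ref{thm-global} applies for every $T$, and it suffices to find the limits of $f^\nu$. By uniqueness $f^\nu_t$ is radial. Its image $g^\nu_t$ satisfies \eqref{weak} with $W_\nu$ in place of $W$.

\textbf{Step 1: Compactness.} Since $|\Omega\delta_\nu(\Omega)|\le1/(2\pi)$, the energy satisfies
\[
\int x\,dg^\nu_t\le\int x\,dg_0+2M^3t.
\]
So the measures are tight on bounded time intervals. By Lemma \ref{lem-W}, the functions $t\mapsto\la\psi,g_t^\nu\ra$ are Lipschitz uniformly in $\nu$. The Arzel\`a--Ascoli theorem gives a subsequence that converges weakly, locally uniformly in time, to a family $g_t$ of mass $M$ and finite energy. Lemma \ref{lem-W} then gives \eqref{weak} whenever $\psi'(0)=0$.

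\textbf{Step 2: No energy is produced at the origin.} Take $\chi\in C_c^\infty([0,\infty))$ with $\chi(x)=x$ near zero, and put $\chi_\eta(x)=\eta\chi(x/\eta)$. By homogeneity,
\[
W[\chi_\eta](x_1,x_2,x_3)=W[\chi](x_1/\eta,x_2/\eta,x_3/\eta).
\]
By Lemma \ref{lem-W}, these functions are uniformly bounded. They tend to zero at every point of $[0,\infty)^3$, both as $\eta\to0$ and as $\eta\to\infty$. For general $\psi$, apply \eqref{weak} to $\psi-\psi'(0)\chi_\eta$ and let $\eta\to0$. Dominated convergence gives \eqref{weak} for $\psi$. Taking $\psi=\chi_\eta$ and $\eta\to\infty$ proves conservation of energy.
\end{proof}

\subsection{Condensation}

Condensation for \eqref{wke} goes back to \cite{EV}, where the convexity inequality \eqref{convex} below also appears; see \cite{Lu} for related arguments for Bose--Einstein particles. We include a proof because we need a bound that is uniform over all weak solutions with the same initial value.

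\begin{proposition}\label{prop-cond}
Let $f_0$ be radial with $f_0(0)>0$. For each $\beta>0$ there is $t_\beta<\infty$ such that every global weak solution with initial value $f_0$ satisfies $\bar\mu_t(\{0\})\ge M-\beta$ for all $t\ge t_\beta$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $f_0$. Taking $\psi=1$ shows that $g_t$ has mass $M$.

\textbf{Step 1: Convexity.} Let $\psi$ be convex and $0<x\le y\le z$. In \eqref{weak} we may replace $W$ by its average $W^{\rm sym}$ over permutations of the variables. The terms with $x_2=z$ are nonnegative by convexity. In the terms with $x_2=x$ or $x_2=y$, the minimum in $W$ equals $x$. Adding them gives
\begin{align}\label{convex}
W^{\rm sym}[\psi](x,y,z)\ge\frac\pi{3\sqrt{yz}}\big(\psi(z+y-x)+\psi(z-y+x)-2\psi(z)\big)\ge0.
\end{align}
By continuity this also holds for $x=0<y$, and $W^{\rm sym}[\psi]\ge0$ everywhere. Hence
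\[
F_\eta(t)=\int e^{-x/\eta}\,dg_t(x)
\]
is nondecreasing in $t$. So is $g_t(\{0\})=\lim_{\eta\to0}F_\eta(t)$. Since $f_0(0)>0$, we have $F_\eta(t)\ge F_\eta(0)\ge c_0\eta^{3/2}$ for $\eta\le1$.

\textbf{Step 2: Mass cannot stay at positive frequencies.} Given $R>0$, put $I_R=[R,2R)$ and $\eta=c_1\min(R,1)^{3/2}$. If $c_1$ is small, then for every $R$ we have $\eta\le\min(1,R/2)$ and $Me^{-R/(2\eta)}\le\frac12c_0\eta^{3/2}$. Thus the interval $[0,R/2]$ contributes at least half of $F_\eta(t)$.

For $\psi=e^{-\cdot/\eta}$, the bracket in \eqref{convex} equals
\[
e^{-x/\eta}e^{-(z-y)/\eta}\big(1-e^{-(y-x)/\eta}\big)^2.
\]
Restricting to $x\le R/2$ and $y,z\in I_R$, we get
\[
F_\eta'(t)\gtrsim\frac{F_\eta(t)}R\iint_{I_R^2}e^{-|z-y|/\eta}\,dg_t(y)dg_t(z)\gtrsim\frac\eta{R^2}F_\eta(t)\,g_t(I_R)^2.
\]
The last inequality follows by dividing $I_R$ into $\lceil R/\eta\rceil$ equal intervals and using the Cauchy--Schwarz inequality. Since $c_0\eta^{3/2}\le F_\eta\le M$,
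\[
\int_0^\infty g_t(I_R)^2\,dt\lesssim\frac{R^2}\eta\log\frac M{c_0\eta^{3/2}}.
\]
For $R\le1$, the right-hand side is $\lesssim R^{1/2}\log(2/R)$. Summing over dyadic intervals by Minkowski's inequality gives
\begin{align}\label{leave}
\int_0^\infty g_t\big((0,R)\big)^2\,dt\le C(R,f_0)\qquad\text{for every }R>0.
\end{align}

\textbf{Step 3: Conclusion.} Choose $\eta$ so large that $F_\eta(0)\ge M-\beta/3$, and then $R$ so large that $Me^{-R/\eta}\le\beta/3$. By Step 1, $g_t([0,R))\ge M-2\beta/3$ for all $t$. Put $t_\beta=1+9C(R,f_0)/\beta^2$. By \eqref{leave}, some $t'\le t_\beta$ satisfies $g_{t'}((0,R))\le\beta/3$. Thus $g_{t'}(\{0\})\ge M-\beta$, and this persists for all later times.
\end{proof}

For such data $T_*<\infty$, since by Theorem \ref{thm-classical} the limit has no atom before $T_*$. So Theorem \ref{thm-weak} does extend past blow-up.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm-weak}, let $f_0(0)>0$. For each $\beta>0$ there is $T_\beta<\infty$, depending only on $f_0$ and $\beta$, such that
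\[
\PP\Big(\sum_{|k|<r}|u_k(t/\lambda^2)|^2\ge M-\beta\Big)\to1\qquad\text{for all }t\ge T_\beta\text{ and }r>0.
\]
\end{corollary}

\begin{proof}
Take $T_\beta=t_{\beta/2}$ and $\varphi(k)=(1-|k|/r)_+$. By Theorem \ref{thm-weak} and Proposition \ref{prop-cond}, every subsequence has a further subsequence along which $\la\varphi,\mu_t\ra$ converges in probability to a number at least $M-\beta/2$. This implies the claim for the full sequence.
\end{proof}

\section{Conclusions and future work}\label{sec5}

Viewed as a resonance-based scheme, \eqref{nls} approximates the broadened kinetic equation whenever the collision frequency is small compared with $\log(1/|\lambda|)$. For slowly vanishing noise this condition survives blow-up. This yields global weak solutions of \eqref{wke} as limits of the NLSE, and condensation of the NLSE spectrum, for either sign of $\lambda$.

Three questions remain. First, our argument after blow-up does not cover polynomially small noise or $\nu=0$. Second, uniqueness for \eqref{weak} would remove the subsequences in Theorem \ref{thm-weak}. Third, Corollary \ref{cor} shows concentration at wave numbers $o(1)$, but does not describe the condensate on finer scales or give a macroscopically occupied mode.

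\appendix
\section{Proof of some lemmas}\label{app}

\subsection{Proof of Lemma \ref{lem-prop}}\label{app1}

\begin{proof}
We adapt the Salem--Zygmund argument for random trigonometric sums. The $H^s$ norm is preserved, so only the $L^\infty$ norm needs an estimate. By the Cauchy--Schwarz inequality and \eqref{choice-s},
\[
\sum_{|k|>\Lambda}|g_k|\lesssim L^{d/2}\Lambda^{d/2-s}\|g\|_{H^s}\le\varepsilon\tn g.
\]
It remains to bound $Z(t,x)=S(t,r)Pg(x)$. Here $P$ has symbol $\chi(k/\Lambda)$, where $0\le\chi\le1$ is smooth, equals one on $|k|\le1$ and vanishes on $|k|\ge2$.

For fixed $(t,x)$, the variable $Z-\E Z$ is a sum of independent centered terms bounded by $2|g_k|$. Hoeffding's inequality gives $\|Z-\E Z\|_{L^p(\PP)}\lesssim\|g\|_{L^2}$. The mean is
\[
\E Z=e^{-\nu(t-r)/2}e^{\bi(t-r)\Delta}Pg.
\]
After rescaling, the $L^1(\R^d)$ norm of the kernel of $e^{\bi t\Delta}P$ is at most a constant times
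\[
\big\|e^{-\bi t\Lambda^2|\cdot|^2}\chi\big\|_{H^d(\R^d)}\lesssim(1+t\Lambda^2)^d.
\]
Hence, for $t-r\le2h$,
\begin{align}\label{pointwise}
\|Z(t,x)\|_{L^p(\PP)}\lesssim\|g\|_{L^2}+e^{-\nu(t-r)/2}\Lambda^{4d}\|g\|_{L^\infty}.
\end{align}

Divide $[r,r+2h]\times\mathbb T_L^d$ into at most $\varepsilon^{-C}$ cells of diameter at most $b=(L\Lambda)^{-d}\Lambda^{-4}$. By the maximal inequality for Brownian motion, the oscillation of $Z$ on one cell has $L^p(\PP)$ norm
\[
\lesssim\Lambda^2\sqrt b\sum_{|k|\le2\Lambda}|g_k|\lesssim\|g\|_{L^2}.
\]
Taking the maximum over the cells costs a factor $\varepsilon^{-C/p}$, which is at most $\Lambda$ for large $p$. Smaller $p$ follow by H\"older's inequality. This proves the first estimate.

For $g=z$ and $t-r=h$, the right-hand side of \eqref{pointwise} is $\lesssim1$. The same argument in the variable $x$ alone gives the second estimate. It also applies to $u(0)$, which has independent centered Fourier coefficients and $\|u(0)\|_{H^s}\lesssim1$.
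\end{proof}

\subsection{Proof of Lemma \ref{lem-Y}}\label{app2}

\begin{proof}
Let $\varrho(k)=\la k\ra^{-d-1}$. Its integrals over affine hyperplanes are uniformly bounded. Hence, for $\phi\in L^1(\R)$, $a\in\R$, $p\ne0$ and $d\ge2$,
\begin{align}\label{plane}
\int|\phi(p\cdot k+a)|\varrho(k)\,dk\lesssim\frac{\|\phi\|_{L^1}}{|p|},\qquad\int\frac{\varrho(k)}{|k-k'|}\,dk\lesssim\frac1{\la k'\ra}.
\end{align}
As a function of $\Omega$, the kernel $G_j$ has integral $\pi\la k_j\ra$. For $j=2,3$, integrate first in $k_1$ and then in the remaining variable. By \eqref{plane}, the result is $\lesssim\|f\|_Y^2$. The case $j=1$ is symmetric to $j=3$. This proves the bound for $\Gamma$.

Now consider the four trilinear terms in \eqref{wke}, with $\delta_\nu$ in place of $\delta$. One of $|k_1|,|k_2|,|k_3|$ is at least $|k|/3$. For arguments of norm one, each product is therefore $\lesssim\varrho(k)\sum_{i<j\le3}\varrho(k_i)\varrho(k_j)$. By the symmetry between $k_1$ and $k_3$, it suffices to consider $i=1$. As a function of $k_3$, the factor $\varrho(k_j)$ is a translate of $\varrho$. Integrating in $k_3$ and then in $k_1$ by \eqref{plane} gives the uniform bound. The argument also applies to $\nu=0$.

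If the three arguments lie in $C_c^\infty$, each term has a fixed compact support in $k$. With $p=k_1-k$, the inner integral has the form
\[
\frac1{2|p|}\int\delta_\nu(a)\,H\Big(\frac a{2|p|}\Big)\,da,
\]
where $H$ is a hyperplane integral that is bounded and Lipschitz, uniformly in $k$ and $k_1$. This differs from its value at $\nu=0$ by
\[
\lesssim|p|^{-3/2}\int\delta_\nu(a)|a|^{1/2}\,da\lesssim\nu^{1/2}|p|^{-3/2}.
\]
Since $|p|^{-3/2}$ is locally integrable, each term converges uniformly and its limit is continuous. Density of $C_c^\infty$ in $Y$ completes the proof.
\end{proof}

\subsection{Proof of Lemma \ref{lem-W}}\label{app3}

\begin{proof}
Extend $\psi$ to $C_b^2(\R)$. Let $r_i=\sqrt{x_i}>0$, and let $r_{\rm mid}\le r_{\max}$ be the two largest of $r_1,r_2,r_3$. In this proof $\E$ denotes the average over the spheres $|k_i|=r_i$. Note that $\Omega=|k_4|^2-x_*$. Put
\[
\Psi=\psi(x_*)+\psi(x_2)-\psi(x_1)-\psi(x_3),\qquad V_\nu=4\pi\Psi\,\E\delta_\nu(\Omega).
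\]
Taylor's formula and $\Omega^2\delta_\nu(\Omega)\lesssim\nu$ give
\begin{gather}
|\Psi|\lesssim\min(1,|x_1-x_2|)\min(1,|x_3-x_2|),\label{Psi}\\
W_\nu[\psi]=V_\nu+4\pi\psi'(x_*)\,\E[\Omega\delta_\nu(\Omega)]+O(\nu).\label{split}
\end{gather}

\textbf{Step 1: The law of $|k_4|^2$.} If $\xi\in\R^3$ is fixed and $k$ is uniform on a sphere of radius $r$, then $|\xi+k|^2$ is uniform on $[(|\xi|-r)^2,(|\xi|+r)^2]$. Apply this first to $k_1+k_3$ and then to $k_4$. It shows that $|k_4|^2$ has density
\[
p(x)=\frac{|I\cap I_x|}{8r_1r_2r_3},\qquad I=[\,|r_1-r_3|,r_1+r_3],\quad I_x=[\,|r_2-\sqrt x|,r_2+\sqrt x],
\]
with $p(x)=0$ for $x<0$. In particular,
\begin{align}\label{density}
p\le(4r_{\rm mid}r_{\max})^{-1}.
\end{align}
If $x_*>0$, the images of $I$ and $I_{x_*}$ under squaring have the same midpoint. The intervals are thus nested, and $|I\cap I_{x_*}|=2\min(r_1,r_2,r_3,\sqrt{x_*})$. Therefore
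\[
W[\psi]=4\pi\Psi\,p(x_*),\qquad V_\nu=4\pi\Psi\,(\delta_\nu*p)(x_*).
\]

\textbf{Step 2: Uniform convergence of $V_\nu$.} If $x_2>100\max(x_1,x_3)$, then $\Omega\ge x_2$ and $x_*<0$. In this case $|V_\nu|\lesssim\nu$ and $W[\psi]=0$. Otherwise one of $|x_1-x_2|$, $|x_3-x_2|$ is $\lesssim r_{\rm mid}^2$, and \eqref{Psi} and \eqref{density} give
\begin{align}\label{Wbound}
|V_\nu|+|W[\psi]|\lesssim\min(r_{\rm mid},r_{\rm mid}^{-1})\min(r_{\max},r_{\max}^{-1}).
\end{align}
Fix $\eta\in(0,1)$. By these bounds, \eqref{Psi} and \eqref{density}, both functions are $\lesssim\eta+\nu$ outside the set
\[
r_{\rm mid}\ge\eta,\qquad r_{\max}\le\eta^{-1},\qquad|x_1-x_2|\ge\eta^3,\qquad|x_3-x_2|\ge\eta^3.
\]
On this set $p$ is uniformly bounded. By compactness, it is enough to show that, along any convergent sequence of triples in the set, the densities $p$ are eventually equicontinuous on a fixed neighbourhood of the limit of $x_*$.

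If all three limiting radii are positive, the densities are uniformly $\frac12$-H\"older. Otherwise exactly one radius tends to zero, and $p$ is eventually constant on such a neighbourhood:
\begin{itemize}
\item If $r_2\to0$, then $I_x\subset I$ and $p=(4r_1r_3)^{-1}$.
\item If $r_1\to0$ and $x_3>x_2$ in the limit, then $I\subset I_x$ and $p=(4r_2r_3)^{-1}$.
\item If $r_1\to0$ and $x_3<x_2$ in the limit, then $x_*<0$ and $p=0$.
\end{itemize}
The case $r_3\to0$ is symmetric. Hence $V_\nu\to W[\psi]$ uniformly on $(0,\infty)^3$. Each $V_\nu$ is continuous on $[0,\infty)^3$, so $W[\psi]$ extends continuously. It vanishes at the origin and at infinity by \eqref{Wbound}.

\textbf{Step 3: The odd term.} The function $b(\Omega)=\Omega\delta_\nu(\Omega)$ is odd, with $|b|\lesssim\min(1,\nu/|\Omega|)$ and $\operatorname{Lip}b\lesssim\nu^{-1}$. We claim that
\begin{align}\label{odd}
|\E b(\Omega)|\lesssim\min\big(1,(\nu/r_{\max}^2)^{1/5}\big).
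\end{align}
By \eqref{density},
\[
\E|b(\Omega)|\lesssim\nu^{1/2}\,\E|\Omega|^{-1/2}\lesssim\big(\nu/(r_{\rm mid}r_{\max})\big)^{1/2}.
\]
If $r_2=r_{\max}$, then either $r_{\max}\le10r_{\rm mid}$ or $\Omega\ge r_{\max}^2$, and \eqref{odd} follows in both cases. Otherwise we may assume $r_3=r_{\max}$. Then $\Omega=2(k_1-k_2)\cdot k_3+O(r_{\rm mid}^2)$, and the first term has a symmetric law. So $|\E b(\Omega)|\lesssim r_{\rm mid}^2/\nu$. The geometric mean of the two bounds, with weights $4/5$ and $1/5$, gives \eqref{odd}.

By \eqref{split}, Step 2 and \eqref{odd}, the functions $W_\nu[\psi]$ are uniformly bounded. If $\psi'(0)=0$, then $|\psi'(x_*)|\lesssim\min(1,r_{\max}^2)$. Hence $|W_\nu[\psi]-V_\nu|\lesssim\nu^{1/5}$, and the uniform convergence follows from Step 2.
\end{proof}

\end{document}
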